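\documentclass[11pt,a4paper]{article}
\usepackage{amsmath,amssymb,amsthm,geometry,enumerate}

\newcommand{\E}{\mathcal{E}}
\newcommand{\F}{\mathcal{F}}
\newcommand{\R}{\mathbb{R}}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\T}{\mathbb{T}}
\newcommand{\X}{\mathbf{X}}
\newcommand{\md}{\mathrm{d}}
\DeclareMathOperator{\tr}{tr}
\DeclareMathOperator{\var}{var}
\DeclareMathOperator{\re}{Re}

\newtheorem{thm}{Theorem}[section]
\newtheorem{prop}[thm]{Proposition}
\newtheorem{lem}[thm]{Lemma}
\newtheorem{cor}[thm]{Corollary}

\begin{document}

\title{Oscillation in the Weyl Law on Sierpi\'nski Carpets}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\begin{abstract}
For all but finitely many classical Sierpi\'nski carpets, we prove that the periodic function in the leading term of the heat trace is not constant. On these carpets the Weyl limit does not exist and the spectral zeta function has non-real poles.
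\end{abstract}

\section{Introduction}

A classical Sierpi\'nski carpet depends on two integers $N$ and $b$ of the same parity, with $1\le b\le N-2$. One cuts a square into $N\times N$ equal squares, discards the central $b\times b$ block, and iterates. We denote the limit set by $K(N,b)$. The carpets with $b=1$ are called \emph{standard}, and $K(3,1)$ is Sierpi\'nski's original example.

Brownian motion on these sets is due to Barlow and Bass \cite{BB89,BB92}. Kusuoka and Zhou \cite{KZ92} obtained a self-similar Dirichlet form from graph approximations, and the two constructions agree by \cite{BBKT10}. On $K(3,1)$, Grigor'yan and Yang \cite{GY19} recovered the same form analytically from non-local forms. Each carpet therefore has a canonical Laplacian, up to a constant factor.

Let $\mathcal N(\lambda)$ count its eigenvalues and let $Z(t)$ be its heat trace. Then $\mathcal N(\lambda)$ is of order $\lambda^{d_s/2}$, where $d_s$ is the \emph{spectral dimension}. The problem of extending Weyl's law to fractals, which goes back to Berry \cite{Ber79}, asks here whether
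\begin{equation}\label{eq_weyl}
\lim_{\lambda\to\infty}\lambda^{-d_s/2}\mathcal N(\lambda)
\end{equation}
exists. The following is known.
\begin{itemize}
\item On post critically finite self-similar sets, Kigami and Lapidus \cite{KL93} showed that the ratio in (\ref{eq_weyl}) either converges or is asymptotically periodic in $\log\lambda$. It does oscillate on the gasket \cite{FS92} and on a class of symmetric fractals \cite{BK97}, because of eigenvalues of very high multiplicity. These proofs depend on finite ramification.
\item On carpets, Hambly \cite{Ham11} and Kajino \cite{Kaj10} proved that $Z(t)\sim t^{-d_s/2}G(\log t)$ as $t\downarrow0$, with $G$ periodic. Steinhurst and Teplyaev \cite{ST13} used such expansions to continue the spectral zeta function meromorphically. Eigenvalues were computed numerically in \cite{BKS13}.
\item Kajino \cite{Kaj13} proved that the heat kernel $p_t(x,x)$ oscillates at almost every $x$. This does not decide what happens after integration in $x$.
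\end{itemize}
The renewal argument that produces $G$ does not tell whether $G$ is constant. This problem is recorded as open in \cite[Section 6.4]{CMT15}.

The main result of this paper is that $G$ is \emph{not} constant once $N$ exceeds an absolute constant $N_0$, whatever $b$ is. Only finitely many classical carpets are left out. We have not computed $N_0$, and the proof needs $N$ to be large, so \emph{the case $K(3,1)$ remains open}.

We now describe the method. Over a long range of scales a carpet with large $N$ resembles a periodic medium, and such a medium has an integer spectral dimension. If $G$ were constant, the exponent $d_s$ would be visible inside this range as well. The hardest case is that of the standard carpets. There the two predictions differ only by a factor $1+O(N^{-2})$. Moreover there is no range of scales free of holes, and the holes change the trace by the same relative order $N^{-2}$.

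The proof has four steps. First, we obtain Poincar\'e and cutoff inequalities whose constants depend on neither $N$ nor $b$. We use the reflected flows of \cite{BB90} and a comparison of Poincar\'e constants in the spirit of \cite{KZ92}. Second, we tile the plane by copies of the carpet and expand the trace to all orders by Bloch theory, as in the spectral approach to homogenization \cite{BS04}. Third, we show that a sparse array of holes changes, to leading order, only the constant in this expansion. This is a counterpart of Maxwell's formula for dilute inclusions. Finally, we remove the unknown higher terms by Richardson extrapolation and compare two scales. The value of $d_s$, which is unknown, is never needed.

\section{Statement of the Main Results}

Let $a=(N-b)/2$ and
$$W=\{0,\ldots,N-1\}^2\setminus\{a,\ldots,a+b-1\}^2,\qquad M=\#W=N^2-b^2=4a(N-a).$$
Put $f_i(x)=(x+i)/N$. Then $K=K(N,b)$ is the non-empty compact set with $K=\bigcup_{i\in W}f_i(K)$. For a word $w=i_1\ldots i_n$, let $f_w=f_{i_1}\circ\cdots\circ f_{i_n}$. Let $\nu$ be the Hausdorff measure on $K$ of total mass one.

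Let $(\E,\F)$ be the canonical Dirichlet form on $L^2(K;\nu)$, and write $\E(u)=\E(u,u)$. It is regular and strongly local, $1\in\F$, and it has the following properties; see \cite{BB92,KZ92,BBKT10} and \cite[Proposition 5.1]{Hin13}.
\begin{enumerate}[(F1)]
\item $\F=\{u\in C(K):u\circ f_i\in\F\text{ for all }i\in W\}$, and $\E(u)=\rho\sum_{i\in W}\E(u\circ f_i)$ for some $\rho>1$.
\item $(\E,\F)$ is invariant under the eight symmetries of the square.
\item There is a smallest finite $\Omega=\Omega(N,b)$ with $(\max u-\min u)^2\le\Omega\,\E(u)$ for all $u\in\F$.
\end{enumerate}
Let $h$ be the function of least energy which equals $0$ on the left side of $K$ and $1$ on the right side. We normalize $\E$ by $\E(h)=1$.

Let $L\ge0$ be the operator of $(\E,\F)$, with eigenvalues $0=\lambda_0<\lambda_1\le\cdots$. Put
$$Z(t)=\sum_{j\ge0}e^{-t\lambda_j},\qquad\tau=M\rho,\qquad\delta=\frac{d_s}2=\frac{\log M}{\log\tau}.$$
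By \cite{Ham11,Kaj10}, there are $\eta>0$ and a positive continuous function $G$ of period $\log\tau$ such that
\begin{equation}\label{eq_trace}
Z(t)=t^{-\delta}G(\log t)+O(t^{-\delta+\eta})\qquad\text{as }t\downarrow0.
\end{equation}
Here $\eta$ and the error term may depend on $K$. The same formula, with the same $G$, holds under the Dirichlet condition on the outer square.

\begin{thm}\label{thm_main}
There exist absolute constants $N_0$ and $c>0$ such that for every carpet $K(N,b)$ with $N\ge N_0$,
$$\frac{\max G}{\min G}\ge1+c\,\frac{b^2}{N^2}.$$
\end{thm}

The left side does not depend on the normalization of $\E$. We have the following consequence.

\begin{cor}\label{cor_main}
Let $N\ge N_0$.
\begin{enumerate}[(1)]
\item The limit (\ref{eq_weyl}) does not exist, under either the Neumann or the Dirichlet condition.
\item The function $\zeta(z)=\sum_{j\ge1}\lambda_j^{-z}$ has a pole at $\delta+2\pi ik/\log\tau$ for some integer $k\ne0$.
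\end{enumerate}
\end{cor}

We work on unions of unit copies of $K$, which we call \emph{cells}. Let $\Lambda$ be a subset of $\Z^2$ or of the torus $\T=(\Z/N\Z)^2$. Put $K_\Lambda=\bigcup_{z\in\Lambda}(z+K)$, give each cell mass one, and denote the $L^2$ norm by $\|\cdot\|_\Lambda$. Let
$$\E_\Lambda(u)=\sum_{z\in\Lambda}\E(u(z+\cdot)),\qquad\E^s_\Lambda(u)=\E_\Lambda(u)+s\|u\|_\Lambda^2.$$
The domain $\F_\Lambda$ consists of the continuous functions on $K_\Lambda$ that belong to $\F$ on each cell and have $\E_\Lambda^1(u)<\infty$. Let $L_\Lambda$ be the associated operator.

Define $W_0=\{0\}$ and $W_n=NW_{n-1}+W$. Then $K_{W_n}=N^nK$, and by (F1) the operator $L_{W_n}$ is unitarily equivalent to $\tau^{-n}L$.

The estimate that lets $N$ tend to infinity is as follows.

\begin{thm}\label{thm_unif}
There exist absolute constants $c,C>0$ such that the following holds for all $N$ and $b$.
\begin{enumerate}[(1)]
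\item If $\Lambda$ consists of two nearest neighbors and $u\in\F_\Lambda$ has mean $\bar u$, then $\|u-\bar u\|_\Lambda^2\le C\E_\Lambda(u)$.
\item $\Omega\le CN^6$.
\item $\lambda_j\ge cj$ for all $j\ge0$.
\end{enumerate}
\end{thm}

Section \ref{sec_unif} contains the proof of Theorem \ref{thm_unif}. Section \ref{sec_local} shows that the trace of the squared resolvent can be computed locally. Section \ref{sec_bloch} treats periodic lattices, and Section \ref{sec_hole} treats a lattice with one hole. Theorem \ref{thm_main} and Corollary \ref{cor_main} are proved in Sections \ref{sec_main} and \ref{sec_cor}.

NOTATION. From now on $c$, $C$ and the constants in $O(\cdot)$ and $\asymp$ are \emph{independent of $N$ and $b$}; their values vary from line to line. The symbol $o(\cdot)$ refers to $N\to\infty$, uniformly in the other parameters. We write $\|\cdot\|_{S_p}$ for the Schatten norms, $|z-z'|$ for the $\ell^\infty$ distance on $\Z^2$ or $\T$, and $1_z$ for multiplication by the indicator of $z+K$.

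\section{Proof of Theorem \ref{thm_unif}}\label{sec_unif}

We begin by attaching a mean value to each side of $K$.

\begin{lem}\label{lem_mean}
For each side $e$ of the unit square there is a linear functional $m_e$ on $\F$ with $\min_eu\le m_e(u)\le\max_eu$. These functionals are permuted by the symmetries of the square, and
$$(m_e(u)-m_{e'}(u))^2\le\begin{cases}\E(u),&\text{if }e,e'\text{ are opposite},\\2\E(u),&\text{if }e,e'\text{ are adjacent}.\end{cases}$$
\end{lem}

\begin{proof}
By uniqueness, $h(x,y)=h(x,1-y)=1-h(1-x,y)$. Suppose that $v=0$ on the left side and $v\ge0$ on the right side. For $t>0$, the function $(h+tv)\wedge1$ has the same values as $h$ on these two sides. Hence $\E(h+tv)\ge\E(h)$, and so $\E(v,h)\ge0$.

It follows that $m_{\rm right}(u):=\E(hu,h)$ lies between the extreme values of $u$ on the right side. It is invariant under $y\mapsto1-y$, so we may define the other three functionals by symmetry. Then $m_{\rm left}(u)=-\E((1-h)u,h)$ and
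$$m_{\rm right}(u)-m_{\rm left}(u)=\E(u,h).$$
This gives the first bound.

For the second, let $\tilde u(x,y)=u(x,y)-u(y,x)$ and $v=\tilde u1_{\{y\ge x\}}$. Since $\tilde u$ vanishes on the diagonal, locality gives $v\in\F$ and $\E(v)=\frac12\E(\tilde u)\le2\E(u)$. (One applies it first to $\tilde u-((-\varepsilon)\vee\tilde u\wedge\varepsilon)$ and lets $\varepsilon\downarrow0$.) Now $m_{\rm right}(v)=0$ and $m_{\rm left}(v)=m_{\rm left}(u)-m_{\rm bottom}(u)$. Apply the first bound to $v$.
\end{proof}

In particular, two adjacent cells assign the same mean value to their common side.

If $f_w(K)$ lies in the column $k\in\{0,\ldots,N^n-1\}$ of level $n$, put
$$X_n=N^{-n}(k+h\circ f_w^{-1})\quad\text{on }f_w(K).$$
The function $X_n$ is continuous because $h(x,0)=h(x,1)$. Hence $X_n\in\F$.

\begin{lem}\label{lem_rho}
We have $N^2/M\le\rho\le N/(2a)$. Consequently
$$N^2\le\tau\le2N^2,\qquad\log\rho\ge b^2/N^2,\qquad M^2\ge2\tau.$$
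\end{lem}

\begin{proof}
The lower bound is the inequality $1=\E(h)\le\E(X_1)=\rho M/N^2$. The set $W$ has $2a$ complete rows. Along each of them the numbers $(m_{\rm right}-m_{\rm left})(h\circ f_i)$ add up to $1$. By Lemma \ref{lem_mean}, the numbers $\E(h\circ f_i)$ in that row add up to at least $1/N$. Thus $1\ge2a\rho/N$. The consequences follow from $M=N^2-b^2$ and $2aN\le M\le4aN$.
\end{proof}

For a function $U$ on a finite set $S\subset\Z^2$, let $D_S(U)$ be the sum of $(U(z)-U(z'))^2$ over nearest neighbors in $S$. Let $\var_SU$ be its variance for the uniform probability on $S$. Put $S_n=W_n\cup(W_n+(N^n,0))$.

\begin{lem}\label{lem_discrete}
For all $n\ge0$, we have $\var_{S_n}U\le(C\rho)^nD_{S_n}(U)$.
\end{lem}

\begin{proof}
The case $n=0$ is trivial. The set $S_1$ is a union of eight rectangles of size $a\times N$. On each of them the variance is at most $C(N/a)D_{S_1}(U)$. By Cauchy--Schwarz for the cross-sectional averages, the same bound holds for the squared difference between the mean over the rectangle and the mean over the $a\times a$ square at either end. Consecutive rectangles in one copy of $W$ share an end square. The two copies contain two adjacent end squares, whose means differ by at most $CD_{S_1}(U)^{1/2}$. Since $N/a\le4\rho$, the case $n=1$ follows.

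In general $S_n=NS_{n-1}+W$. Let $\bar U$ be the function on $S_{n-1}$ obtained by averaging $U$ over the copies of $W$. The case $n=1$ gives
$$D_{S_{n-1}}(\bar U)\le C\rho D_{S_n}(U),\qquad\var_{S_n}U\le\var_{S_{n-1}}\bar U+C\rho D_{S_n}(U).$$
We conclude by induction.
\end{proof}

\begin{proof}[Proof of Theorem \ref{thm_unif}]
Let $\sigma$ be the best constant in (1); it is finite by (F3). Given $u$ on two adjacent cells, define $U$ on $S_4$ by taking the mean value $m_{\rm left}$ of $u$ on each subcell of level $4$. Lemma \ref{lem_mean} gives $D_{S_4}(U)\le C\rho^{-4}\E_\Lambda(u)$, so $\var_{S_4}U\le C\E_\Lambda(u)$ by Lemma \ref{lem_discrete}. Viewing $U$ as a step function, we have $\|u-U\|_\Lambda^2\le\Omega\tau^{-4}\E_\Lambda(u)$ by (F3). Hence
\begin{equation}\label{eq_boot}
\sigma\le C+CN^{-8}\Omega.
\end{equation}

By even reflection, $\int_K(u-\bar u)^2\md\nu\le\sigma\E(u)$ for $u\in\F$. So the means of $u$ over a subcell of level $n$ and over one of its children differ by at most $(M\sigma\rho^{-n}\E(u))^{1/2}$. We sum over $n$ and use $1-\rho^{-1/2}\ge N^{-2}/2$ to obtain
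$$\Omega\le16N^6\sigma.$$
Together with (\ref{eq_boot}), this bounds $\sigma$ for all large $N$. Only finitely many carpets remain, so (1) and (2) are proved.

Combining (1) with the Poincar\'e inequality on $\Z^2$, we get
\begin{equation}\label{eq_PI}
\|u-\bar u\|_\Lambda^2\le Cr^2\E_\Lambda(u)
\end{equation}
whenever $\Lambda$ is a rectangle with sides at most $r$, or a square of side $3r$ with its middle square of side $r$ removed.

For an integer $1\le r\le N$, split $W$ into at most $C(N/r)^2$ rectangles with sides at most $r$. By (\ref{eq_PI}) and the min-max principle, $\lambda_j\ge c\tau/r^2$ for $j\ge C(N/r)^2$. Since also $\lambda_1\ge c$, we obtain (3) for $j\le N^2$. Neumann bracketing gives $\lambda_{jM}\ge\tau\lambda_j\ge M\lambda_j$, which extends (3) to all $j$.
\end{proof}

We also need cutoff functions. Put $X=X_4$ and $Y(x,y)=X(y,x)$. Extend $\X=(X,Y)$ continuously to $K_{\Z^2}$ by $\X(\cdot+z)=\X+z$. The map $\X$ sends each cell into the unit square containing it, and each side of that square into itself. Let $\mu_X$ be the energy measure of $X$, of total mass $\E(X)$ on $K$; see \cite[Section 3.2]{FOT11}.

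\begin{cor}\label{cor_cut}
For all $u\in\F$, we have
\begin{equation}\label{eq_mult}
\int_Ku^2\,\md\mu_X\le C\Big(\E(u)+\int_Ku^2\md\nu\Big).
\end{equation}
If $\varphi$ is smooth on the unit square at $z$, with $|\varphi|\le1$ and $|\nabla\varphi|\le C/r$ for some $r\ge1$, then
\begin{equation}\label{eq_cut}
\E_{\{z\}}(\varphi(\X)u)\le C\E_{\{z\}}(u)+Cr^{-2}\|u\|_{\{z\}}^2.
\end{equation}
\end{cor}

\begin{proof}
By (F1), the left side of (\ref{eq_mult}) is at most $\rho^4N^{-8}\sum_{|w|=4}\max_K(u\circ f_w)^2$. Since $\rho^4N^{-8}\le16M^{-4}$, (F3) bounds this by $C\int u^2\md\nu+C\Omega\tau^{-4}\E(u)$. Now use Theorem \ref{thm_unif} (2). Inequality (\ref{eq_cut}) follows by the product rule and the chain rule.
\end{proof}

\section{Locality of the Resolvent}\label{sec_local}

For $0<s\le1$ and $z\in\Lambda$, let
$$R_\Lambda=(L_\Lambda+s)^{-1},\qquad\phi_\Lambda(z,s)=\|R_\Lambda1_z\|_{S_2}^2.$$
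If $\Lambda$ is finite, then $\tr R_\Lambda^2=\sum_{z\in\Lambda}\phi_\Lambda(z,s)$. Crude powers of $1/s$ are sufficient below.

\begin{lem}\label{lem_local}
We have $\phi_\Lambda(z,s)\le Cs^{-4}$. If $\Lambda$ and $\Lambda'$ coincide within distance $r\ge1$ of $z$, then
$$|\phi_\Lambda(z,s)-\phi_{\Lambda'}(z,s)|\le Cs^{-5}e^{-csr}.$$
For subsets of $\T$, we assume $r<N/4$ and identify the neighborhood of $z$ with a square in $\Z^2$.
\end{lem}

\begin{proof}
Let $f$ be a unit vector supported in the cell $z$, and let $u=R_\Lambda f$. Then $u$ minimizes $\E^s_\Lambda(v)-2(f,v)$, and $\E_\Lambda^s(u)\le1/s$. Let $t_k$ be the part of $\E_\Lambda^s(u)$ coming from the cells at distance at least $k$ from $z$.

For $k\ge1$, take a cutoff $\chi_k=\varphi(\X)$ which equals $1$ on the cells at distance less than $k$ and vanishes outside the open square formed by those at distance at most $k$. Comparing $u$ with $\chi_ku$ and using (\ref{eq_cut}), we find $t_k\le Cs^{-1}(t_k-t_{k+1})$. Hence $t_k\le Cs^{-1}e^{-csk}$. On $\T$ we argue in this way for $k<N/4$ and use the monotonicity of $t_k$ afterwards. In operator norm, this gives
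$$\|1_{z'}R_\Lambda1_z\|\le Cs^{-1}e^{-cs|z-z'|}.$$

We may assume that $r$ is an integer. Consider the functions that vanish outside the open square used for $\chi_r$. The $\E^s$-orthogonal projection of $u$ onto this space solves a Dirichlet problem in the square, so it is the same for $\Lambda$ and $\Lambda'$. Its squared $\E^s$-distance to $u$ is at most $\E_\Lambda^s(u-\chi_ru)\le Cs^{-2}e^{-csr}$. Therefore
$$\|1_{z'}R_\Lambda1_z-1_{z'}R_{\Lambda'}1_z\|\le Cs^{-3/2}e^{-csr}\qquad\text{for }|z-z'|\le r.$$

By the variational formula for the resolvent, $1_zR_\Lambda1_z\le(L+s)^{-1}$. Theorem \ref{thm_unif} (3) then gives $\|R_\Lambda^{1/2}1_z\|_{S_3}^2\le C/s$, and H\"older's inequality gives $\|1_{z'}R_\Lambda1_z\|_{S_{3/2}}\le C/s$. Since $\|A\|_{S_2}^2\le\|A\|^{1/2}\|A\|_{S_{3/2}}^{3/2}$, the last two displayed bounds also hold in $S_2$, with a smaller $c$. Both assertions follow from $\phi_\Lambda(z,s)=\sum_{z'}\|1_{z'}R_\Lambda1_z\|^2_{S_2}$.
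\end{proof}

\section{Periodic Lattices}\label{sec_bloch}

Let $d\in\{1,2\}$ and identify $\Z^1$ with $\Z\times\{0\}$. We use complex-valued functions in this section and the next. For $\xi\in[-\pi,\pi]^d$, restrict $\E$ to those $u\in\F$ which extend continuously to $K_{\Z^d}$ by the rule $u(\cdot+z)=e^{i\xi\cdot z}u$. Let $\lambda_j(\xi)$, $j\ge0$, be the eigenvalues of this form. Let $\psi_{j,\xi}$ be eigenfunctions, orthonormal on $K$ and extended by the same rule. Then $\lambda_j(\xi)\ge\lambda_j\ge cj$, and the Bloch decomposition gives
$$\phi_d(s):=\phi_{\Z^d}(0,s)=\frac1{(2\pi)^d}\int_{[-\pi,\pi]^d}\sum_{j\ge0}\frac{\md\xi}{(\lambda_j(\xi)+s)^2}.$$

\begin{lem}\label{lem_bloch}
\begin{enumerate}[(1)]
\item $\lambda_0(\xi)\asymp|\xi|^2$ on $[-\pi,\pi]^d$.
\item $\lambda_0(\xi)$ extends to an even holomorphic function, bounded by $C$, on the complex ball $|\xi|<c$. In particular, $\lambda_0(\xi)=q(\xi)+O(|\xi|^4)$ for a quadratic form $q(\xi)\asymp|\xi|^2$.
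\item For real $|\xi|<c$, one can choose $\psi_{0,\xi}=1+ig_\xi+O(|\xi|^2)$ in the norm of $\F$. Here $g_\xi$ is real-valued, linear in $\xi$, and of norm $O(|\xi|)$.
\end{enumerate}
\end{lem}

\begin{proof}
For the upper bound in (1), use the test function $e^{i\xi\cdot\X}$. For the lower bound, let $\bar u$ be the mean of $u$ on $K$. Theorem \ref{thm_unif} (1) gives $|e^{i\xi_k}-1|^2|\bar u|^2\le C\E(u)$ for $k\le d$, and $\int_K|u|^2\md\nu\le|\bar u|^2+C\E(u)$.

Write $u=e^{i\xi\cdot\X}v$ with $v$ periodic. By the product rule, the form in $v$ is $\E$ plus a polynomial in $\xi$ of degree two without constant term. By (\ref{eq_mult}), the coefficients of this polynomial are forms of norm at most $C$ on $\F$. At $\xi=0$ the eigenvalue $0$ is simple and the rest of the spectrum lies above $c$. So on a fixed circle around $0$, the Neumann series for the resolvent converges in the form norm for all complex $\xi$ in a fixed ball, with uniform bounds; cf.\ \cite[Section VII.4]{Kat95}.

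Thus $\lambda_0(\xi)$ and the eigenvector $v_\xi$ of mean one are holomorphic and uniformly bounded in a fixed ball. Complex conjugation gives $\lambda_0(-\xi)=\lambda_0(\xi)$ and $v_{-\xi}=\overline{v_\xi}$ for real $\xi$. Hence the linear term of $e^{i\xi\cdot\X}v_\xi$ is purely imaginary, and the $L^2$ norm of this function is $1+O(|\xi|^2)$. This proves (2) and (3).
\end{proof}

\begin{prop}\label{prop_plane}
For every integer $m\ge2$ there are numbers $\alpha_j,\beta_j$ depending on $K$, with $\alpha_0\asymp1$, such that for $0<s\le c$,
$$\Big|s\phi_2(s)-\alpha_0-\sum_{j=1}^m(\alpha_j+\beta_j\log s)s^j\Big|\le C_ms^m.$$
The constant $C_m$ depends only on $m$.
\end{prop}

\begin{proof}
For a unit vector $\omega$, the function $r\mapsto r(\lambda_0(r\omega)/r^2)^{1/2}$ is odd, holomorphic and bounded in a fixed disc, with derivative $\asymp1$ at $0$. Let $r(\cdot,\omega)$ be its inverse in a smaller fixed disc. For $0\le E\le c_0$, with $c_0$ a small absolute constant, the area of $\{\xi:\lambda_0(\xi)\le E\}$ is
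$$\frac12\int_{|\omega|=1}r(\sqrt E,\omega)^2\,\md\omega.$$
Since $r(\cdot,\omega)$ is odd, this is a bounded holomorphic function of $E$ in a fixed disc. Therefore the spectrum below $c_0$ contributes $\int_0^{c_0}n(E)(E+s)^{-2}\md E$ to $\phi_2(s)$, where $n(0)\asymp1$ and each derivative of $n$ is bounded uniformly in $K$.

Expand $n$ by Taylor's formula up to order $m$. Modulo a bounded holomorphic function of $|s|<c_0/2$, the integral $\int_0^{c_0}E^j(E+s)^{-2}\md E$ equals $1/s$ if $j=0$, and a multiple of $s^{j-1}\log s$ if $j\ge1$. The Taylor remainder and the spectrum above $c_0$ contribute a function of $s\in[0,1]$ whose derivatives up to order $m-1$ are bounded by $C_m$. Expanding the regular terms at $s=0$ completes the proof.
\end{proof}

\begin{prop}\label{prop_strip}
There is $\alpha\asymp1$ such that for every strip $\Lambda=\Z\times\{0,\ldots,w-1\}$ and $0<s\le1$,
$$\sum_{k=0}^{w-1}\phi_\Lambda((0,k),s)=\alpha s^{-3/2}+O(s^{-1/2}+w^5).$$
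\end{prop}

\begin{proof}
For $w=1$, replace $\lambda_0(\xi)$ by $q(\xi)$ and extend the integral to $\R$. By Lemma \ref{lem_bloch}, the error is $O(s^{-1/2})$.

In general, fold the strip onto its first row along the lines $y\in\Z$, and let $U$ be the pull-back by this folding. Both $U$ and $U^*$ preserve the form domains, $U^*U=w$, and $\E_\Lambda(Uf,g)=\E_\Z(f,U^*g)$. So the range of $U$ reduces $L_\Lambda$, and it contributes $\phi_1(s)$ to the sum.

Functions in the orthogonal complement have mean zero on each column. In each Bloch fiber, the eigenvalues on this complement are therefore bounded below by the positive eigenvalues of one free column. By (\ref{eq_PI}) and bracketing, the $j$-th of these is at least $\max(c/w^2,\lambda_{\lfloor j/w\rfloor})$. Hence the complement contributes $O(w^5)$.
\end{proof}

\section{One Hole}\label{sec_hole}

Let $Q\subset\T$ be a $b\times b$ block and let $\T'=\T\setminus Q$. The following result says that removing $Q$ changes the trace by $\beta/s$ to leading order, where $\beta$ does not depend on $s$.

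\begin{prop}\label{prop_hole}
There are absolute constants $C_0$ and $\kappa\in(0,1/4]$ with the following property. If $N$ is large and $b\le N^{1/2}$, there is a number $\beta=\beta(N,b)$ with $|\beta|\le C_0b^{C_0}$ such that
$$\big|s(\tr R_{\T'}^2-\tr R_\T^2)-\beta\big|\le C_0b^{C_0}s^\kappa\qquad\text{for all }s\in[1/N,1].$$
\end{prop}

\begin{proof}
In this proof, $\lesssim$ and $O_b(\cdot)$ allow a factor $Cb^C$. We place $K_Q$ in $[0,b]^2$ and denote by $B_k$ the concentric block of side $3^kb$. Fix $k_s\ge1$ with $3^{k_s}\asymp s^{-1/4}$. The block $B_{k_s+1}$ fits into $\T$.

\emph{Step 1. Extension into the hole.} Let $w\in\F_{\T'}$. Put $x_0=-x$, $x_1=2b-x$, $\chi_0=1-X/b$ and $\chi_1=X/b$. Define $y_j$ and $\chi'_j$ in the same way from $y$ and $Y$. The Coons interpolant
$$\sum_i\chi_iw(x_i,y)+\sum_j\chi'_jw(x,y_j)-\sum_{i,j}\chi_i\chi'_jw(x_i,y_j)$$
belongs to $\F_Q$ and agrees with $w$ on the boundary of $[0,b]^2$. Let $Hw\in\F_Q$ be the function of least energy with these boundary values. Let $\hat w\in\F_\T$ be $w$ extended by $Hw$. Subtracting a constant from $w$ and using (\ref{eq_cut}) and (\ref{eq_PI}) on $B_1\setminus Q$, we get
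\begin{equation}\label{eq_ext1}
\E_Q(Hw)\lesssim\E_{\T'}(w).
\end{equation}
Applying (\ref{eq_PI}) to $\hat w$ on $B_k$ gives $\|Hw\|_Q^2\lesssim9^{-k}\|w\|_{\T'}^2+9^k\E_{\T'}(w)$. For $k=k_s$, this becomes
\begin{equation}\label{eq_ext2}
\|Hw\|_Q^2\lesssim s^{-1/2}\E_{\T'}^s(w).
\end{equation}
We define $Hu$ for $u\in\F_Q$ in the same way from its boundary values. Then $\E_Q(Hu)\le\E_Q(u)$. Extending $u-Hu$ by zero and using (\ref{eq_PI}), we also get $\|u-Hu\|_Q^2\lesssim\E_Q(u)$.

\emph{Step 2. A resolvent identity.} Write $R=R_\T$. Define a positive operator $\hat R$ on $L^2(K_\T)$ by
$$(f,\hat Rf)=\sup_{v\in\F_{\T'}}\{2\re(f,\hat v)-\E_{\T'}^s(v)\}.$$
Its compression to $L^2(K_{\T'})$ is $R_{\T'}$. Let $u=Rf$. Then $(f,\hat v)=\E_{\T'}^s(u,v)+\E_Q^s(u,Hv)$. Substituting $v=u+w$, we obtain
$$(f,\hat Rf)=(f,Rf)+T_s(u|_{K_Q}),$$
where, for $u\in\F_Q$,
\begin{equation}\label{eq_T}
T_s(u)=2\re\E_Q^s(u,Hu)-\E_Q^s(u)+\sup_{w\in\F_{\T'}}\{2\re\E_Q^s(u,Hw)-\E_{\T'}^s(w)\}.
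\end{equation}
The supremum is a squared dual norm, so $T_s$ is the Hermitian extension of a real quadratic form. By Step 1, $|T_s(u)|\lesssim\E_Q^s(u)$. Formula (\ref{eq_T}) and this bound also make sense for $s=0$.

\emph{Step 3. Reduction to the lowest band.} The functions $N^{-1}\psi_{j,\xi}$, with $\xi\in(2\pi/N)\Z^2\cap(-\pi,\pi]^2$, form an orthonormal eigenbasis of $L_\T$. Define $J$ from $L^2(K_\T)$ to the Hilbert space $(\F_Q,\E_Q^s)$ by $Jf=(Rf)|_{K_Q}$. Then
$$JJ^*=\frac1{N^2}\sum_\xi\sum_j\frac{\psi_{j,\xi}\otimes\psi_{j,\xi}}{(\lambda_j(\xi)+s)^2}.$$
For fixed $\xi$, the functions $\psi_{j,\xi}$ are orthogonal in this space, with squared norms $b^2(\lambda_j(\xi)+s)$. Put $D=\hat R-R$. Step 2 and the triangle inequality in $\xi$ give
$$\|D\|_{S_2}\lesssim\|JJ^*\|_{S_2}\le\frac{b^2}{N^2}\sum_\xi\Big(\sum_j(\lambda_j(\xi)+s)^{-2}\Big)^{1/2}\lesssim\log\frac2s.$$
The same argument in $L^2(K_Q)$ gives $\|1_QR1_Q\|_{S_2}\lesssim\log(2/s)$. By translation invariance, $\|R1_Q\|_{S_2}^2=b^2N^{-2}\tr R^2\lesssim1/s$. We insert $\hat R=R+D$ into
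$$\tr R_{\T'}^2=\|\hat R\|_{S_2}^2-2\|\hat R1_Q\|_{S_2}^2+\|1_Q\hat R1_Q\|_{S_2}^2$$
and find
$$\tr R_{\T'}^2-\tr R^2=2\tr(RD)-2b^2N^{-2}\tr R^2+O_b(s^{-3/4}).$$
Compute the two traces on the right in the eigenbasis. The terms with $j\ge1$ contribute $O_b(1)$, because $|T_s(\psi_{j,\xi})|\lesssim\lambda_j(\xi)+s$. Hence
\begin{equation}\label{eq_band}
\tr R_{\T'}^2-\tr R^2=\frac2{N^2}\sum_\xi\Big[\frac{T_s(\psi_{0,\xi})}{(\lambda_0(\xi)+s)^3}-\frac{b^2}{(\lambda_0(\xi)+s)^2}\Big]+O_b(s^{-3/4}).
\end{equation}

\emph{Step 4. Dependence of $T_s$ on $s$.} By (\ref{eq_T}) and (\ref{eq_ext2}),
\begin{equation}\label{eq_T1}
T_s(1)=sb^2+O_b(s^{3/2}).
\end{equation}
We claim that there is an absolute $\kappa\in(0,1/4]$ such that for real $g$ with $\E^1_Q(g)\le1$,
\begin{equation}\label{eq_Tg}
|T_s(g)-T_0(g)|\lesssim s^\kappa.
\end{equation}
The first two terms of (\ref{eq_T}) change by $O_b(s)$. By (\ref{eq_ext2}), $s|(g,Hw)|\lesssim s^{3/4}\E_{\T'}^s(w)^{1/2}$. So it is enough to compare $I_s$ with $I_0$, where
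$$I_s=\sup_w\{2\ell(w)-\E_{\T'}^s(w)\},\qquad\ell(w)=\E_Q(g,Hw),$$
and $w$ is real. By (\ref{eq_ext1}), $I_s\le I_0\lesssim1$.

For the reverse bound we use Widman's hole-filling argument \cite{Wid71}. Since $\ell(1)=0$, the supremum $I_0$ is attained at some $w$, and $\E_{\T'}(w)=I_0$. For $1\le k\le k_s$, let $e_k$ be the energy of $w$ outside $B_k$, and let $\bar w_k$ be its mean on $B_{k+1}\setminus B_k$. Put $w_k=\varphi(\X)(w-\bar w_k)$, where $\varphi=1$ on the square of $B_k$, $\varphi=0$ outside that of $B_{k+1}$, and $|\nabla\varphi|\le C/(3^kb)$. Then $\ell(w_k)=\ell(w)$. The maximality of $w$, (\ref{eq_cut}) and (\ref{eq_PI}) give
$$\E_{\T'}(w)\le\E_{\T'}(w_k)\le\E_{\T'}(w)-e_k+C(e_k-e_{k+1}),$$
with an absolute constant $C$. Thus $e_{k+1}\le(1-1/C)e_k$, and so $e_{k_s}\lesssim s^\kappa$ for some absolute $\kappa\in(0,1/4]$. Also $\|w_k\|_{\T'}^2\lesssim9^k$, by (\ref{eq_PI}) for $\hat w$ on $B_{k+1}$. Testing $I_s$ with $w_{k_s}$ yields $I_s\ge I_0-O_b(s^\kappa+s^{1/2})$. This proves (\ref{eq_Tg}).

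\emph{Step 5. Summation.} Extend $g_\xi$ from Lemma \ref{lem_bloch} by $g_\xi(\cdot+z)=g_\xi+\xi\cdot z$. For $|\xi|<c$ we have $\psi_{0,\xi}=1+ig_\xi+O_b(|\xi|^2)$ in the norm of $\F_Q$. Since $g_\xi$ is real, $T_s(1+ig_\xi)=T_s(1)+T_s(g_\xi)$. Let $q'(\xi)=T_0(g_\xi)$. This is a quadratic form in $\xi$, independent of $s$, with $|q'(\xi)|\lesssim|\xi|^2$. By (\ref{eq_T1}) and (\ref{eq_Tg}),
$$T_s(\psi_{0,\xi})=sb^2+q'(\xi)+O_b\big((s^\kappa+|\xi|)(s+|\xi|^2)\big).$$
For $|\xi|\ge c$ the same estimate is trivial. Insert it into (\ref{eq_band}) and replace $\lambda_0(\xi)$ by $q(\xi)$. The result is
$$s(\tr R_{\T'}^2-\tr R^2)=\frac2{N^2s}\sum_\xi F\Big(\frac\xi{\sqrt s}\Big)+O_b(s^\kappa),\qquad F=\frac{b^2+q'}{(1+q)^3}-\frac{b^2}{(1+q)^2}.$$
This is a Riemann sum of mesh $2\pi/(N\sqrt s)\le2\pi\sqrt s$ over a square of side $2\pi/\sqrt s$. Since $|F(x)|+|\nabla F(x)|\lesssim(1+|x|)^{-4}$, it equals $\beta+O_b(\sqrt s)$, where $\beta=(2\pi^2)^{-1}\int_{\R^2}F$.
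\end{proof}

\section{Proof of Theorem \ref{thm_main}}\label{sec_main}

Let $\theta=\max G/\min G-1$. We may assume that $\theta$ is smaller than any given absolute constant, since otherwise there is nothing to prove.

Since $\tau^\delta=M$, formula (\ref{eq_trace}) gives $M^{-n}Z(t/\tau^n)\to t^{-\delta}G(\log t)$. By dominated convergence,
$$\Phi(s):=\lim_{n\to\infty}\frac1{M^n}\sum_{z\in W_n}\phi_{W_n}(z,s)=\int_0^\infty e^{-st}t^{1-\delta}G(\log t)\,\md t.$$
Hence, with $A'=\Gamma(2-\delta)\min G$,
\begin{equation}\label{eq_power}
A's^{\delta-2}\le\Phi(s)\le(1+\theta)A's^{\delta-2}.
\end{equation}

We now compute $\Phi$ in a second way. Fix $\vartheta\in(0,1/100]$ with $C_0\vartheta\le\kappa/60$. In each case below we choose $\gamma\in\{1,\vartheta\}$ and take
\begin{equation}\label{eq_range}
N^{-\gamma/10}\le s\le N^{-\gamma/30},\qquad r=\lceil N^{\gamma/5}\rceil.
\end{equation}
Then the error $Cs^{-5}e^{-csr}$ in Lemma \ref{lem_local} is smaller than any power of $1/N$. We shall compare the two values
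$$s_1=N^{-\gamma/10},\qquad s_2=N^{-\gamma/20}.$$
For $0\le j<n$, the set $W_n$ has $M^{n-j-1}$ square holes of side $bN^j$. The proportion of its cells within distance $r$ of the outer boundary tends to zero as $n\to\infty$.

\medskip\noindent\emph{Case 1: $b\le N^\vartheta$.} Take $\gamma=1$. The proportion of cells within distance $r$ of a hole with $j\ge1$ is at most
$$C\sum_{j\ge1}rbN^jM^{-j-1}\le CrbN^{-3}.$$
These cells contribute $O(rbN^{-3}s^{-4})=o(N^{-2})$ to $\Phi$. Around any other cell away from the outer boundary, $W_n$ coincides up to distance $r$ with $W+N\Z^2$, that is, with $\T'$. Since $W_n$ is a union of translates of $W$, Lemma \ref{lem_local} gives
$$\Phi(s)=M^{-1}\tr R_{\T'}^2+o(N^{-2}).$$
The same lemma gives $N^{-2}\tr R_\T^2=\phi_2(s)+o(N^{-2})$. By the choice of $\vartheta$, we have $b^{C_0}s^\kappa=o(1)$. Proposition \ref{prop_hole} therefore yields
\begin{equation}\label{eq_case1}
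s\Phi(s)=\frac{N^2}Ms\phi_2(s)+\frac\beta M+o(N^{-2}),\qquad\frac\beta M=o(1).
\end{equation}

\medskip\noindent\emph{Case 2: $a,b\ge N^\vartheta$.} Take $\gamma=\vartheta$. Since $M\ge2aN$ and $\max(a,b)\ge N/3$, the proportion of cells within distance $r$ of any hole is at most
$$C\sum_{j\ge0}rbN^jM^{-j-1}\le\frac{Crb}{aN}\le CrN^{-\vartheta}\frac{b^2}{N^2}.$$
As $rN^{-\vartheta}s^{-4}=o(1)$, Lemma \ref{lem_local} gives
\begin{equation}\label{eq_case2}
s\Phi(s)=s\phi_2(s)+o(b^2/N^2).
\end{equation}

\medskip\noindent\emph{Conclusion in Cases 1 and 2.} Let $m=\lceil90/\vartheta\rceil$, so that $s^m\le N^{-3}$. By (\ref{eq_case1}), (\ref{eq_case2}) and Proposition \ref{prop_plane}, in the range (\ref{eq_range}) we have
$$\Psi(s):=s\Phi(s)=A+\sum_{j=1}^m(A_j+A_j^*\log s)s^j+o(b^2/N^2).$$
The coefficients do not depend on $s$, and $A\asymp1$. Define
$$p(x)=\prod_{j=1}^m\Big(\frac{2^j-x}{2^j-1}\Big)^2=\sum_{k=0}^{2m}p_kx^k,\qquad\mathcal Df(s)=\sum_{k=0}^{2m}p_kf(2^ks).$$
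The operator $\mathcal D$ does not depend on $K$. It preserves constants, and it annihilates $s^j$ and $s^j\log s$ for $1\le j\le m$. For large $N$, all the points $2^ks_1$ and $2^ks_2$ lie in the range (\ref{eq_range}). Hence
$$\frac{\mathcal D\Psi(s_1)}{\mathcal D\Psi(s_2)}=1+o(b^2/N^2).$$

On the other hand, let $\varepsilon=1-\delta=\log\rho/\log\tau\in(0,1)$. By (\ref{eq_power}),
$$\mathcal D\Psi(s)=A's^{-\varepsilon}\big(p(2^{-\varepsilon})+O(\theta)\big),\qquad p(2^{-\varepsilon})\ge1.$$
Comparing the last two displays, we find
$$(s_2/s_1)^\varepsilon=1+O(\theta)+o(b^2/N^2).$$
But Lemma \ref{lem_rho} gives $\log\tau\le3\log N$ and therefore
$$(s_2/s_1)^\varepsilon\ge\rho^{\gamma/60}\ge1+\frac\vartheta{60}\frac{b^2}{N^2}.$$
So $\theta\ge cb^2/N^2$ for all large $N$.

\medskip\noindent\emph{Case 3: $a\le N^\vartheta$.} Take $\gamma=1$ and $s\in\{s_1,s_2\}$. The set $W_n$ is a union of square frames of width $a$. From both ends of each arm of each frame, discard a piece of length $a+r+1$. The discarded cells have proportion $O(r/N)$. Around each remaining cell, $W_n$ coincides up to distance $r$ with a strip of width $a$ or $2a$, and the remaining cells form complete cross-sections of these strips.

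The number of cross-sections, divided by $M^n$, lies in $[1/(4a),1/a]$ and does not depend on $s$. Let $\varrho$ be a limit point of this ratio as $n\to\infty$. By Lemma \ref{lem_local} and Proposition \ref{prop_strip},
$$\Phi(s)=\varrho\big(\alpha s^{-3/2}+O(s^{-1/2}+a^5)\big)+O(rN^{-1}s^{-4})=\varrho\alpha s^{-3/2}(1+o(1)),$$
where we used $\vartheta\le1/100$. Comparing with (\ref{eq_power}), we get
$$(s_2/s_1)^{\delta-1/2}\le1+\theta+o(1).$$
By Lemma \ref{lem_rho}, $\delta-\frac12=\log(M^2/\tau)/(2\log\tau)\ge\log2/(6\log N)$. So the left side is at least $2^{1/120}$, and $\theta\ge c$ for all large $N$.

\medskip
The three cases cover all $b$, and the theorem is proved.\qed

\section{Proof of Corollary \ref{cor_main}}\label{sec_cor}

(1) Under either boundary condition, $Z(t)=t\int_0^\infty e^{-t\lambda}\mathcal N(\lambda)\,\md\lambda$. If the limit (\ref{eq_weyl}) existed, then $t^\delta Z(t)$ would converge as $t\downarrow0$. By (\ref{eq_trace}), $G$ would be constant, contrary to Theorem \ref{thm_main}.

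(2) For $\re z>\delta$ we have $\Gamma(z)\zeta(z)=\int_0^\infty t^{z-1}(Z(t)-1)\,\md t$. We may assume $\eta<\delta$. By (\ref{eq_trace}), this integral differs by a function holomorphic in $\re z>\delta-\eta$ from
$$\int_0^1t^{z-\delta-1}G(\log t)\,\md t=\frac1{1-\tau^{\delta-z}}\int_{-\log\tau}^0e^{(z-\delta)x}G(x)\,\md x.$$
The residues of this function at the points $\delta+2\pi ik/\log\tau$ are the Fourier coefficients of $G$. By Theorem \ref{thm_main}, one of them with $k\ne0$ does not vanish.\qed

\end{document}
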